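\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\CV}{\mathrm{CV}}
\newcommand{\Val}{\mathrm{Val}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spn}{span}

\title{The spherical Hadwiger theorem for all isotropic groups,\\
and the density of smooth valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
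\maketitle

\begin{abstract}
We prove that every continuous valuation on spherical convex sets, with no
invariance assumed, is a uniform limit of smooth valuations. We also prove the
Euclidean analogue, which answers an open question on Alesker's quasi-smooth
valuations. As a consequence, the spherical Hadwiger theorem extends to every
compact group of isometries that is transitive on unit tangent vectors, and to
values in any finite-dimensional representation. The transitivity condition is
necessary. The spaces of continuous $G_2$-invariant valuations on $\Sp^6$ and
$\mathrm{Spin}(7)$-invariant valuations on $\Sp^7$ have dimensions $12$ and $10$,
and we give a basis of the continuous $O(n+1)$-equivariant symmetric tensor
valuations of every rank. Finally, on polytopes the scalar $SO(n+1)$ theorem holds
under Lebesgue measurability alone.
\end{abstract}

\section{Introduction}

Let $\K(\Sp^n)$ be the compact space of intersections of $\Sp^n$ with closed convex
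cones in $\R^{n+1}$. It carries the Hausdorff topology, with $\emptyset$ isolated.
A set is \emph{proper} if it lies in an open hemisphere. A \emph{valuation} satisfies
$\mu(\emptyset)=0$ and $\mu(K)+\mu(L)=\mu(K\cup L)+\mu(K\cap L)$ whenever
$K,L,K\cup L$ are in its domain. Let $\CV$ be the Banach space of continuous real
valuations on $\K(\Sp^n)$, with the supremum norm.

Let $\U=\{(x,u)\in\Sp^n\times\Sp^n:x\perp u\}$ be the unit tangent bundle. The normal
cycle $N(K)$ is the naturally oriented set of $(x,u)\in\U$ with $x\in K$ and
$\langle u,y\rangle\le0$ for all $y\in K$. A valuation is \emph{smooth} if it has the form
\begin{equation}\label{eq:smooth}
 K\longmapsto\int_K f\,d\vol+\int_{N(K)}\omega,
 \qquad f\in C^\infty(\Sp^n),\quad \omega\in\Omega^{n-1}(\U).
\end{equation}
Smooth valuations on the compact convex sets $\K(\R^n)$ are defined in the same way,
with $\R^n\times\Sp^{n-1}$ in place of $\U$. We write $\Val_k$ for the space of
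continuous, translation-invariant, $k$-homogeneous valuations on $\K(\R^n)$.

\subsection*{Previous results}

Wang and Wu \cite{WW}, and independently Knoerr \cite{K1}, proved the spherical
Hadwiger theorem: the $SO(n+1)$-invariant elements of $\CV$ are the linear combinations
of the spherical intrinsic volumes $V_0,\dots,V_n$. Knoerr needs continuity only on proper
polytopes. Fu \cite{Fu} and Lotz \cite{L1} replaced continuity by monotonicity. Lotz
\cite{L2} gave a further proof whose vanishing step needs only that a residual valuation
be integrable over orthoschemes. There are hyperbolic versions \cite{Fu,K3}, and a
Euclidean version for Borel measurable valuations on polytopes \cite{K2}.

These theorems concern scalar valuations invariant under all orientation-preserving
isometries. For $G_2$ on $\Sp^6$ and $\mathrm{Spin}(7)$ on $\Sp^7$, Solanes and Wannerer
\cite{SW} determined the \emph{smooth} invariant valuations. To pass from smooth to
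continuous valuations one needs an approximation theorem. For translation-invariant
valuations this is due to Alesker \cite{A01,A06}. Without translation invariance,
Alesker's theory \cite{A06} assumes \emph{quasi-smoothness}, a differentiability condition
on $(t,x)\mapsto\mu(tA+x)$ up to $t=0$, uniform in $A$. As recorded in
\cite[Introduction]{K1}, it was not known whether every continuous valuation on $\K(\R^n)$
can be approximated by quasi-smooth ones. For affine-smooth valuations, Knoerr
\cite[Theorem 3.1]{K1} obtains differentiability for each fixed polytope, without
uniformity in the polytope.

\subsection*{New results}

We assume $n\ge2$, except in Theorem~\ref{thm:meas}. The group $\Gamma=GL(n+1,\R)$ acts on
cones, hence on $\K(\Sp^n)$, and on $\CV$ by $(g\mu)(K)=\mu(g^{-1}K)$. Let $\CV^\infty$ be the
space of $\mu$ for which $g\mapsto g\mu$ is a smooth map into $\CV$.

\begin{theorem}\label{thm:dense}
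$\CV^\infty$ is exactly the space of smooth valuations \eqref{eq:smooth}. In particular, every
continuous valuation on $\K(\Sp^n)$ is a uniform limit of smooth valuations.
\end{theorem}

Write $\R^{n+1}=\R e_0\oplus\R^n$. If $E$ is a finite-dimensional real representation of a
closed subgroup $G\subset O(n+1)$, then $(\CV\otimes E)^G$ is the space of continuous
$E$-valued valuations with $\mu(gK)=g\mu(K)$ for all $g\in G$.

\begin{theorem}[Equivariant spherical Hadwiger theorem]\label{thm:main}
Let $G$ and $E$ be as above, and let $H=G\cap O(n)$ be the stabilizer of $e_0$.
\begin{enumerate}
\item[(i)] The smooth elements of $(\CV\otimes E)^G$ are dense in it.
\item[(ii)] If $G$ is transitive on $\U$, then every element of $(\CV\otimes E)^G$ is smooth, and
\[
 \dim(\CV\otimes E)^G=\sum_{k=0}^n\dim(\Val_k\otimes E)^H<\infty .
\]
\item[(iii)] If $G$ is not transitive on $\U$, then $\dim\CV^G=\infty$.
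\end{enumerate}
\end{theorem}

For $G=SO(n+1)$ and $E=\R$, the sum equals $n+1$ by Hadwiger's Euclidean theorem. Since the $V_j$
are linearly independent, this case is the main theorem of \cite{WW}, which our proof does not use.
For $G=SO(n+1)$ and arbitrary $E$, the sum can be read off from \cite{ABS}.

The groups $G_2$ and $\mathrm{Spin}(7)$ are transitive on the unit tangent bundles of $\Sp^6$ and
$\Sp^7$, with stabilizers $SU(3)$ and $G_2$. For these stabilizers and $E=\R$, Bernig
\cite{B09,B11} computed the sum to be $12$ and $10$. This gives the following.

\begin{corollary}\label{cor:exc}
The space of continuous $G_2$-invariant valuations on $\K(\Sp^6)$ has dimension $12$. The space of
continuous $\mathrm{Spin}(7)$-invariant valuations on $\K(\Sp^7)$ has dimension $10$. They coincide
with the spaces of smooth valuations determined in \cite{SW}.
\end{corollary}

To our knowledge, even finite-dimensionality was not known in these two cases.

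For $0\le k<n$, let $\Theta_k(K,\cdot)$ be the $k$th support measure of $K$ on $\U$. When $K$ has smooth
boundary with outer normal $u(x)$, it is given by
$\int f\,d\Theta_k(K,\cdot)=\int_{\partial K}f(x,u(x))\,s_{n-1-k}(x)\,dx$, where $s_j$ is the $j$th
elementary symmetric function of the principal curvatures. Using symmetric tensor products, put
\[
 \Phi_k^{a,b}(K)=\int_{\U} x^au^b\,d\Theta_k(K,\cdot)\quad(k<n),\qquad
 \Phi_n^{a,0}(K)=\int_Kx^a\,dx,\qquad Q=\sum_{i=0}^ne_i^2 .
\]

\begin{corollary}\label{cor:tensor}
The continuous $O(n+1)$-equivariant valuations $\K(\Sp^n)\to\Sym^r\R^{n+1}$ have the basis
\[
 Q^l\Phi_k^{a,b},\qquad 0\le k\le n,\quad 2l+a+b=r,\quad b\ne1,\quad b=0\text{ if }k\in\{0,n\},
\]
where $l,a,b$ are nonnegative integers.
\end{corollary}

Rank $0$ is the scalar theorem. Rank $1$ characterizes the $n+1$ curvature centroids
$\Phi_k^{1,0}$. Unlike its Euclidean model \cite{A99}, the corollary has no polynomiality hypothesis.

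By Lemma~\ref{lem:ext}, all these statements also hold for valuations defined only on proper sets.
Smooth valuations on $\R^n$ are quasi-smooth \cite{A06}, so the next theorem answers the
approximation question above.

\begin{theorem}\label{thm:euclid}
Every continuous valuation on $\K(\R^n)$ is a limit of smooth valuations, uniformly on bounded
families of convex bodies. The approximating valuations can be chosen polynomial under translations.
\end{theorem}

Our last result weakens the regularity hypothesis of the scalar theorem. For linearly independent
vectors $v=(v_1,\dots,v_m)$, write $[v]=\pos(v_1,\dots,v_m)\cap\Sp^n$, where $\pos$ is the positive hull.

\begin{theorem}\label{thm:meas}
Let $n\ge1$, and let $\mu$ be an $SO(n+1)$-invariant real valuation on proper spherical polytopes. If
$v\mapsto\mu([v])$ is Lebesgue measurable on $GL(n+1,\R)$, then $\mu$ is a linear combination of
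$V_0,\dots,V_n$.
\end{theorem}

No boundedness or integrability is assumed. Continuous valuations satisfy the hypothesis, and so do
monotone ones (Remark~\ref{rem:mono}).

\subsection*{Method}

The main new step is Proposition~\ref{prop:key}. We cut off a valuation and expand it in a Fourier series
with respect to translations. An invertible slicing operator turns each Fourier mode into a
translation-invariant valuation. McMullen's polynomiality theorem then gives smoothness under dilations,
uniformly over all convex bodies in a cube.

Section~\ref{sec:filt} adapts Alesker's filtration argument \cite{A06} to the sphere. The use of
$GL(n+1,\R)$-smoothing together with gnomonic charts is taken from Knoerr \cite{K1}.
Section~\ref{sec:meas} is independent of Sections~\ref{sec:key}--\ref{sec:cons}. It combines a variant of
Lotz's flag identity \cite{L2} with a Steinhaus-type argument.

\section{Standard tools}

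Put $B_r=[-r,r]^n$. Let $\K_r$ be the compact space of nonempty compact convex subsets of $B_r$, and let
$\|\varphi\|_r=\sup_{A\in\K_r}|\varphi(A)|$. We use the following known facts.

\begin{enumerate}
\item[(F1)] Let $A_j\to A$ in $\K(\R^n)$, and let $L$ be closed and convex. If $A$ misses $L$ or meets its
interior, then $A_j\cap L\to A\cap L$ \cite[Theorem 1.8.10]{Sch}. The same holds in $\K(\Sp^n)$ for proper $L$;
see \cite[Section 5]{WW}.

\item[(F2)] (McMullen, Hadwiger; see \cite[Chapter 6]{Sch}.) Every continuous translation-invariant valuation
is a sum $\nu=\nu_0+\dots+\nu_n$ with $\nu_k\in\Val_k$, and $\Val_n=\R\vol$. Interpolation of the polynomial
$\nu(tA)$ on $[0,1]$ gives $\|\nu_k\|_1\le C_n\|\nu\|_1$. With the norm $\|\cdot\|_1$, $\Val_k$ is a Banach
representation of $GL(n,\R)$.

\item[(F3)] The smooth vectors of a strongly continuous Banach representation of a Lie group are dense. They
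form a Fr\'echet space with seminorms $\|D\,\cdot\|$, where $D$ ranges over the enveloping algebra. Their orbit
maps are smooth as maps into this Fr\'echet space.

\item[(F4)] Normal cycles of Euclidean and spherical convex sets are currents of finite mass, and have the
valuation property. On $\K(\R^n)$ they are weakly continuous, with bounded mass on each $\K_r$.
Orientation-preserving diffeomorphisms carry normal cycles to normal cycles through their action on conormal
directions. See \cite{RZ}.

\item[(F5)] (Alesker \cite[Theorem 5.2.1]{A06}.) For $0\le k<n$, let $\Omega_k$ be the Fr\'echet space of smooth
translation-invariant forms of bidegree $(k,n-1-k)$ on $\R^n\times\Sp^{n-1}$. Let $\Val_k^\infty$ be the space of
$GL(n,\R)$-smooth vectors in $\Val_k$. Then $(\Lambda\omega)(A)=\int_{N(A)}\omega$ defines a continuous
surjection $\Lambda:\Omega_k\to\Val_k^\infty$.

\item[(F6)] If $F\to F'$ is a continuous linear surjection of Fr\'echet spaces and $M$ is a compact manifold, then
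every smooth map $M\to F'$ lifts to a smooth map $M\to F$. Indeed,
$C^\infty(M,F)=C^\infty(M)\widehat\otimes F$, and this tensor product preserves surjections
\cite[Chapters 43, 44, 50]{Tr}.
\end{enumerate}

\begin{lemma}\label{lem:ext}
A valuation on proper spherical convex sets has a unique extension to a valuation on $\K(\Sp^n)$. If the valuation
is continuous, so is its extension.
\end{lemma}

\begin{proof}
The first statement is \cite[Lemma 4.1]{WW}. It is proved by cutting with the coordinate hyperplanes, so it
also holds for polytopes. The second is stated in Hack's thesis (see \cite[Section 5]{WW}). We include a proof.

Regard the extension $\mu$ as a function of cones. We prove continuity at $C$ by induction on
$\dim(C\cap-C)$. Pointed cones form an open set, which settles dimension $0$. Otherwise choose $p\ne0$ with
$\pm p\in C$. Let $L^0=p^\perp$, and let $L^\pm$ be the closed halfspaces that it bounds.

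Suppose $C_j\to C$. We claim that $C_j\cap L\to C\cap L$ for each $L\in\{L^+,L^-,L^0\}$. Limits of points of
$C_j\cap L$ lie in $C\cap L$. Conversely, let $x\in C\cap L$, and choose $x_j,p_j^\pm\in C_j$ tending to $x$ and
$\pm p$. If $x\notin L^0$, then $x_j\in L$ eventually. If $x\in L^0$, adding to $x_j$ a nonnegative $o(1)$ multiple
of $p_j^+$ or $p_j^-$ moves it into $C_j\cap L^0$. This proves the claim.

The three cones $C\cap L$ have smaller lineality spaces than $C$. The identity
\[
 \mu(C_j)=\mu(C_j\cap L^+)+\mu(C_j\cap L^-)-\mu(C_j\cap L^0)
\]
therefore gives $\mu(C_j)\to\mu(C)$.
\end{proof}

\section{Smoothness under translations implies smoothness under dilations}\label{sec:key}

In this section, valuations are complex-valued and defined on $\K(\R^n)$.

Fix $\xi\in\R^n\setminus\{0\}$, and write $A_s=\{y\in A:\langle\xi,y\rangle\le s\}$. For a continuous valuation
$\psi$ and $f\in C^\infty(\R)$, define
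\begin{equation}\label{eq:M}
 (M_f\psi)(A)=f(b)\psi(A)-\int_{-\infty}^bf'(s)\,\psi(A_s)\,ds,
 \qquad b\ge\max_{y\in A}\langle\xi,y\rangle .
\end{equation}
The function $m_A(s)=\psi(A_s)$ is bounded. It is zero for $s<\min_A\langle\xi,\cdot\rangle$ and equals $\psi(A)$
for $s\ge\max_A\langle\xi,\cdot\rangle$. By (F1), it is continuous except possibly at $\min_A\langle\xi,\cdot\rangle$.
Its distributional derivative $m_A'$ thus has compact support, and \eqref{eq:M} equals $\langle m_A',f\rangle$.
In particular, \eqref{eq:M} does not depend on $b$.

\begin{lemma}\label{lem:M}
\begin{enumerate}
\item[(a)] $M_f\psi$ is a continuous valuation.
\item[(b)] $M_1\psi=\psi$ and $M_fM_h\psi=M_{fh}\psi$.
\item[(c)] Suppose $\psi(A+z)=e^{i\langle\xi,z\rangle}\psi(A)$ for all $A$ and $z$. Then $\nu=M_{e^{-is}}\psi$ is
translation invariant, and $\psi=M_{e^{is}}\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
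(a) For each $s$, the map $A\mapsto\psi(A_s)$ is a valuation. By (F1), it is continuous at a given $A$ for all but one
value of $s$. Apply dominated convergence.

(b) The first identity is clear. Applying \eqref{eq:M} to $A_s$ with $b=s$ gives
\[
 (M_h\psi)(A_s)=h(s)m_A(s)-\int_{-\infty}^sh'(r)m_A(r)\,dr .
\]
The distributional derivative of this function of $s$ is $hm_A'$. Hence
$(M_fM_h\psi)(A)=\langle hm_A',f\rangle=(M_{fh}\psi)(A)$.

(c) Put $c=\langle\xi,z\rangle$. Since $(A+z)_s=A_{s-c}+z$, we have $m_{A+z}(s)=e^{ic}m_A(s-c)$. Therefore
\[
 \nu(A+z)=e^{ic}\langle m_A',e^{-i(s+c)}\rangle=\nu(A).
\]
The last assertion follows from (b).
\end{proof}

\begin{proposition}\label{prop:key}
Let $\varphi$ be a continuous valuation such that $z\mapsto\varphi(A+z)$ is smooth for every $A$. Suppose that each
derivative $\partial^\alpha\varphi(A):=\partial_z^\alpha\varphi(A+z)|_{z=0}$ is continuous in $A$. Then, for every
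$m\ge0$, the derivative $\partial_t^m\varphi(tA)$ exists and is continuous on $[0,1]\times\K_1$. It satisfies
\begin{equation}\label{eq:key}
 |\partial_t^m\varphi(tA)|\le C_{n,m}\max_{|\alpha|\le m+n+3}\|\partial^\alpha\varphi\|_3 .
\end{equation}
\end{proposition}

\begin{proof}
Put $p_N=\max_{|\alpha|\le N}\|\partial^\alpha\varphi\|_3$. The constants below depend only on $n$ and on the orders of
differentiation.

\emph{Step 1: cutting off.} Fix a smooth probability density $\rho$ supported in $B_1$, and set
\begin{equation}\label{eq:cut}
 \tilde\varphi(A)=\int_{\R^n}\rho(y)\,\varphi\bigl(A\cap(B_2+y)\bigr)\,dy .
\end{equation}
This is a valuation. By (F1), the integrand is continuous at a given $A$ unless $y$ lies in the null set
$\partial(A-B_2)$. So $\tilde\varphi$ is continuous. Since $B_1\subset B_2+y\subset B_3$ for $y\in B_1$,
\begin{equation}\label{eq:cutprop}
 \tilde\varphi=\varphi\ \text{ on }\K_1,\qquad
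 \tilde\varphi(A)=\tilde\varphi(A\cap B_3)\ \text{ for all }A .
\end{equation}
So far we have used only the continuity of $\varphi$.

A change of variables gives
\[
 \tilde\varphi(A+z)=\int\rho(y+z)\,\varphi\bigl((A\cap(B_2+y))+z\bigr)\,dy .
\]
When $y+z\in B_1$, the argument of $\varphi$ lies in $B_3$. By Leibniz's rule, $z\mapsto\tilde\varphi(A+z)$ is smooth,
and its derivatives of order at most $N$ are bounded by $Cp_N$. This function has compact support, and the support lies
in $B_4$ if $A\in\K_1$.

\emph{Step 2: Fourier expansion.} For $\xi\in\mathbb Z^n$, put
\[
 \varphi_\xi(A)=(2\pi)^{-n}\int_{\R^n}e^{-i\langle\xi,z\rangle}\tilde\varphi(A+z)\,dz .
\]
This is a continuous valuation with $\varphi_\xi(A+z)=e^{i\langle\xi,z\rangle}\varphi_\xi(A)$. Integration by parts gives
\begin{equation}\label{eq:decay}
 \|\varphi_\xi\|_1\le C(1+|\xi|)^{-N}p_N .
\end{equation}
Since $2\pi>4$, the Poisson summation formula gives
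\begin{equation}\label{eq:poisson}
 \varphi(A)=\sum_{w\in2\pi\mathbb Z^n}\tilde\varphi(A+w)=\sum_{\xi\in\mathbb Z^n}\varphi_\xi(A)
 \qquad(A\in\K_1).
\end{equation}

\emph{Step 3: dilating one mode.} Let $\xi\ne0$ and $b=\sum_j|\xi_j|$. By Lemma~\ref{lem:M},
$\nu=M_{e^{-is}}\varphi_\xi$ is a continuous translation-invariant valuation. By \eqref{eq:M},
$\|\nu\|_1\le(1+2b)\|\varphi_\xi\|_1$. Decompose $\nu=\sum_k\nu_k$ by (F2).

Let $A\in\K_1$ and $0<t\le1$. We evaluate $\varphi_\xi=M_{e^{is}}\nu$ at $tA$, taking the upper limit $tb$ in
\eqref{eq:M}. Substituting $s=tr$ and using $(tA)_{tr}=tA_r$, we obtain
\begin{equation}\label{eq:mode}
 \varphi_\xi(tA)=\sum_{k=0}^nt^k\Bigl(e^{itb}\nu_k(A)-it\int_{-b}^be^{itr}\nu_k(A_r)\,dr\Bigr).
\end{equation}
By continuity, this holds at $t=0$ as well. On the right, $t$ no longer occurs in the argument of any valuation.
Hence all $t$-derivatives exist. They are continuous on $[0,1]\times\K_1$ by (F1) and dominated convergence, and
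\[
 |\partial_t^m\varphi_\xi(tA)|\le C(1+b)^{m+1}\|\nu\|_1\le C'(1+|\xi|)^{m+2}\|\varphi_\xi\|_1 .
\]
For $\xi=0$, the same conclusions follow directly from (F2).

By \eqref{eq:decay} with $N=m+n+3$, these bounds are summable over $\xi$. So \eqref{eq:poisson}, evaluated at $tA$, can
be differentiated term by term, with uniform convergence on $[0,1]\times\K_1$. This proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:dense}}\label{sec:filt}

The action of $\Gamma$ on the compact space $\K(\Sp^n)$ is jointly continuous. Its action on $\CV$ is therefore strongly
continuous, and (F3) applies.

Define the gnomonic chart $\iota:\R^n\to\Sp^n$ and its lift $J:\R^n\times\Sp^{n-1}\to\U$ by
\[
 \iota(y)=\frac{(1,y)}{\sqrt{1+|y|^2}},\qquad
 J(y,u)=\Bigl(\iota(y),\frac{(-\langle u,y\rangle,u)}{\sqrt{1+\langle u,y\rangle^2}}\Bigr).
\]
The map $J$ is a diffeomorphism onto the part of $\U$ over the open hemisphere centred at $e_0$. It maps fibres to fibres,
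commutes with $SO(n)$, and carries $N(A)$ to $N(\iota A)$. Every proper set has the form $g\iota A$ with $g\in SO(n+1)$.
We identify an affine automorphism $a:y\mapsto hy+z$ with
$\left(\begin{smallmatrix}1&0\\z&h\end{smallmatrix}\right)\in\Gamma$. Then $a\iota A=\iota(aA)$.

By (F4) and Lemma~\ref{lem:ext}, every smooth valuation belongs to $\CV$. The map from pairs $(f,\omega)$ to $\CV$ is
continuous by the closed graph theorem. For $\det g>0$, the value of \eqref{eq:smooth} at $gK$ is obtained by pulling back
$f\,d\vol$ and $\omega$, and these pullbacks depend smoothly on $g$. Thus smooth valuations belong to $\CV^\infty$.
It remains to prove the converse.

\subsection*{The filtration and its symbols}

Let $\mu\in\CV^\infty$. The valuation $\varphi(A)=\mu(\iota A)$ satisfies the hypotheses of Proposition~\ref{prop:key}.
Indeed, $\partial^\alpha\varphi(A)=(D_\alpha\mu)(\iota A)$ for fixed elements $D_\alpha$ of the enveloping algebra.
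The right side of \eqref{eq:key} is thus bounded by a continuous seminorm of $\mu\in\CV^\infty$. Consequently
\[
 c_j:\CV^\infty\to C(\K_1),\qquad c_j(\mu)(A)=\frac1{j!}\,\partial_t^j\mu(\iota(tA))\Big|_{t=0},
\]
is a continuous linear map. By (F3), $g\mapsto c_j(g^{-1}\mu)$ is a smooth map $\Gamma\to C(\K_1)$. Taylor's formula and
\eqref{eq:key} give
\begin{equation}\label{eq:taylor}
 \mu(g\iota(tA))=\sum_{j=0}^kt^jc_j(g^{-1}\mu)(A)+O(t^{k+1}),
\end{equation}
uniformly for $t\in[0,1]$, $A\in\K_1$, and $g$ in a compact subset of $\Gamma$.

Put $W_0=\CV^\infty$. For $k\ge1$, put
\[
 W_k=\{\mu\in\CV^\infty:\ |\mu(K)|\le C(\diam K)^k\text{ for some $C$ and all }K\ne\emptyset\}.
\]
Each element of $\Gamma$ acts on $\Sp^n$ by a Lipschitz map, so $W_k$ is $\Gamma$-invariant.

\begin{lemma}\label{lem:W}
A valuation $\mu\in\CV^\infty$ lies in $W_k$ if and only if $c_j(g^{-1}\mu)=0$ for all $j<k$ and all $g\in SO(n+1)$.
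In that case the same holds for all $g\in\Gamma$. In particular, $W_k$ is closed in $\CV^\infty$. Moreover, $W_{n+1}=0$.
\end{lemma}

\begin{proof}
If $\mu\in W_k$, then $\mu(g\iota(tA))=O(t^k)$ for every $g\in\Gamma$, so these coefficients vanish. Conversely, let $K$ have
diameter $r\le\pi/4$, and choose $g\in SO(n+1)$ with $ge_0\in K$. Then $K=g\iota(tA)$ with $t=\tan r$ and $A\in\K_1$. Since
\eqref{eq:taylor} is uniform, $|\mu(K)|\le Cr^k$. For larger diameters, use the boundedness of $\mu$.

Now let $\mu\in W_{n+1}$, and let $K=g\iota A$ be proper. Cut $A$ successively by the hyperplanes $y_j\in N^{-1}\mathbb Z$.
The valuation identity writes $\mu(K)$ as a signed sum of $O(N^n)$ values on sets of diameter $O(1/N)$. Hence
$\mu(K)=O(1/N)$, so $\mu(K)=0$. By Lemma~\ref{lem:ext}, $\mu=0$.
\end{proof}

For $0\le k\le n$ and $\mu\in W_k$, define the \emph{symbol}
\[
 \sigma_k\mu(g)(A)=\lim_{t\downarrow0}t^{-k}\mu(g\iota(tA)),\qquad g\in\Gamma,\quad A\in\K(\R^n).
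\]
By \eqref{eq:taylor} and rescaling, the limit exists locally uniformly in $(g,A)$. On $\K_1$ it equals $c_k(g^{-1}\mu)$.
So $\sigma_k\mu(g)$ is a continuous $k$-homogeneous valuation, and it depends continuously on $g$.

It is also translation invariant. If $\tau_z$ denotes translation by $z$, then
$g\iota(t(A+z))=g\tau_{tz}\iota(tA)$. Since $g\tau_{tz}\to g$ and the limit is locally uniform in $g$, the limits for $A+z$ and
$A$ agree. Thus $\sigma_k\mu:\Gamma\to\Val_k$ is a smooth map, because $\Val_k$ is a closed subspace of $C(\K_1)$.

By definition,
\begin{equation}\label{eq:equiv}
 \sigma_k\mu(gh)(A)=\sigma_k\mu(g)(hA)\qquad(h\in GL(n,\R)).
\end{equation}
Hence $(g,h)\mapsto h\cdot\sigma_k\mu(g)=\sigma_k\mu(gh^{-1})$ is smooth. This means that $\sigma_k\mu$ is a smooth map into the
Fr\'echet space $\Val_k^\infty$.

Let $\mathcal S_k$ be the space of smooth maps $s:O(n+1)\to\Val_k^\infty$ with $s(gh)(A)=s(g)(hA)$ for $h\in O(n)$. Such a map is
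determined by its restriction to $SO(n+1)$. The group $O(n+1)$ acts on $\mathcal S_k$ by $(as)(g)=s(a^{-1}g)$.

\begin{proposition}\label{prop:exact}
For $0\le k\le n$, the sequence
\[
 0\longrightarrow W_{k+1}\longrightarrow W_k\xrightarrow{\ \sigma_k\ }\mathcal S_k\longrightarrow0
\]
is exact and $O(n+1)$-equivariant. Every $s\in\mathcal S_k$ is the symbol of a valuation in $W_k$ of the form \eqref{eq:smooth}.
\end{proposition}

\begin{proof}
Equivariance is immediate, and Lemma~\ref{lem:W} identifies the kernel. It remains to prove the last assertion.
If $k=n$, then $s(g)=f(ge_0)\vol$ for some $f\in C^\infty(\Sp^n)$, and we take $K\mapsto\int_Kf\,d\vol$.

Let $k<n$. By (F5) and (F6), there is a smooth family $\omega_g\in\Omega_k$, indexed by $g\in SO(n+1)$, with
$\Lambda\omega_g=s(g)$. Replace $\omega_g$ by the average $\int_{SO(n)}(h^{-1})^*\omega_{gh}\,dh$. This preserves
$\Lambda\omega_g=s(g)$, and it ensures that $\omega_{gh}=h^*\omega_g$ for $h\in SO(n)$.

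Define an $(n-1)$-form $\omega$ on $\U$ by requiring, for all $g\in SO(n+1)$, that
\begin{equation}\label{eq:glue}
 (gJ)^*\omega=\omega_g\quad\text{at each point of }\{0\}\times\Sp^{n-1}.
\end{equation}
The equality is meant on the full tangent space of $\R^n\times\Sp^{n-1}$. It prescribes $\omega$ at the points over $ge_0$.
The prescriptions for $g$ and $gh$ agree, because $hJ=Jh$ and $\omega_{gh}=h^*\omega_g$. Local sections of
$SO(n+1)\to\Sp^n$ show that $\omega$ is smooth.

At every point of $\U$, the form $\omega$ vanishes when at least $n-k$ of its arguments are tangent to the fibre. Since $gJ$
preserves fibres, every term of $(gJ)^*\omega$ contains at least $k$ factors $dy_j$, at every point of $\R^n\times\Sp^{n-1}$.
Put $\delta_t(y,u)=(ty,u)$. Together with \eqref{eq:glue}, this gives
\[
 \delta_t^*(gJ)^*\omega=t^k\omega_g+O(t^{k+1})
\]
uniformly on compact sets. Integrating over $N(A)$, we get
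\[
 \int_{N(g\iota(tA))}\omega=t^ks(g)(A)+O(t^{k+1}).
\]
By Lemma~\ref{lem:W}, the valuation $K\mapsto\int_{N(K)}\omega$ lies in $W_k$. Its symbol is $s$.
\end{proof}

To finish the proof of Theorem~\ref{thm:dense}, let $\mu\in\CV^\infty=W_0$. By Proposition~\ref{prop:exact}, we can subtract smooth
valuations from $\mu$ to reach $W_1$, then $W_2$, and finally $W_{n+1}=0$. So $\mu$ is smooth. Density follows from (F3). \qed

\section{Consequences}\label{sec:cons}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) Averaging over $G$ is a bounded projection of $\CV\otimes E$ onto $(\CV\otimes E)^G$. It preserves the dense subspace
$\CV^\infty\otimes E$. Apply Theorem~\ref{thm:dense}.

For the other two parts, note that averaging preserves $W_k\otimes E$ and commutes with $\sigma_k$, since the maps $c_j$ are
continuous. Proposition~\ref{prop:exact} therefore gives exact sequences
\begin{equation}\label{eq:inv}
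 0\to(W_{k+1}\otimes E)^G\to(W_k\otimes E)^G\to(\mathcal S_k\otimes E)^G\to0 .
\end{equation}
If $G$ is transitive on $\Sp^n$, then multiplication $G\times O(n)\to O(n+1)$ is a surjective submersion. Evaluation at the identity
is then an isomorphism
\begin{equation}\label{eq:frob}
 (\mathcal S_k\otimes E)^G\cong(\Val_k^\infty\otimes E)^H .
\end{equation}
Its inverse sends $\nu$ to the map $s$ given by $s(ah)(A)=a\,\nu(hA)$ for $a\in G$ and $h\in O(n)$.

(ii) Here $H$ is transitive on the connected manifold $\Sp^{n-1}$, and hence so is its identity component $H_0\subset SO(n)$.
For $k<n$, an element of $(\Omega_k\otimes E)^{H_0}$ is determined by its value at one point. By (F5) and averaging,
$(\Val_k^\infty\otimes E)^{H_0}$ is therefore finite-dimensional. For $k=n$ this follows from (F2).

So $(\Val_k^\infty\otimes E)^H$ is finite-dimensional. By (F3) and averaging, it is dense in $(\Val_k\otimes E)^H$, so the two spaces
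are equal. Now \eqref{eq:inv}, \eqref{eq:frob} and $W_{n+1}=0$ show that $(\CV^\infty\otimes E)^G$ has the stated finite dimension.
It is thus closed in $(\CV\otimes E)^G$. It is also dense by (i), so it is the whole space.

(iii) A compact Lie group acting non-transitively on a connected compact manifold has a nonconstant smooth invariant function.
The powers of that function are linearly independent. If $G$ is not transitive on $\Sp^n$, the valuations $\int_Kf\,d\vol$ with
$f$ invariant therefore span an infinite-dimensional space.

Otherwise $G$ is transitive on $\Sp^n$, and $H$ is not transitive on $\Sp^{n-1}$. Let $S_{n-1}(A,\cdot)$ be the surface area measure.
For smooth $H$-invariant $f$, the valuation $A\mapsto\int f\,dS_{n-1}(A,\cdot)$ lies in $(\Val_{n-1}^\infty)^H$. By Minkowski's existence
theorem, it vanishes only if $f$ is linear. Hence $(\Val_{n-1}^\infty)^H$ is infinite-dimensional. By \eqref{eq:inv} and
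\eqref{eq:frob}, so is $\CV^G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tensor}]
For $k<n$, let $\kappa_k\in\Omega_k$ be the Euclidean Lipschitz--Killing form. It is $SO(n)$-invariant, and its restriction to $N(A)$
is the $k$th Euclidean support measure. Put $T_k^b(A)=\int_{N(A)}u^b\kappa_k$, $T_n^0=\vol$, and $q=Q-e_0^2$.

We use the Euclidean classification of translation-invariant tensor valuations (\cite{A99,HSS}; see also \cite{ABS}). It says that
$(\Val_k\otimes\Sym^m\R^n)^{O(n)}$ has the basis $q^lT_k^b$, where $2l+b=m$, $b\ne1$, and $b=0$ if $k\in\{0,n\}$.

Since $\Sym^r\R^{n+1}=\bigoplus_ae_0^a\Sym^{r-a}\R^n$, the valuations $q^le_0^aT_k^b$, with indices as in the corollary, form a basis of
$(\Val_k\otimes\Sym^r\R^{n+1})^{O(n)}$. Replacing $q$ by $Q=q+e_0^2$ is a unitriangular change of basis.

The form on $\U$ obtained from the constant family $\omega_g=\kappa_k$ by \eqref{eq:glue} is the spherical Lipschitz--Killing form, which
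represents $\Theta_k$. Indeed, $\iota$ preserves the metric and the second fundamental forms of hypersurfaces at the origin. Thus
$\Phi_k^{a,b}$ comes from the family $\omega_g=(ge_0)^a(gu)^b\kappa_k$.

The proof of Proposition~\ref{prop:exact} shows that the equivariant valuation $Q^l\Phi_k^{a,b}$ lies in $W_k\otimes\Sym^r\R^{n+1}$, and that
its symbol at the identity is $Q^le_0^aT_k^b$. The same holds for $k=n$. For each $k$ these symbols form a basis. The corollary now follows
from \eqref{eq:inv}, \eqref{eq:frob} and Theorem~\ref{thm:main}(ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euclid}]
By rescaling, it suffices to approximate a continuous valuation $\varphi$ uniformly on $\K_1$. Let $\tilde\varphi$ be the cut-off
\eqref{eq:cut}, and put
\[
 \mu(K)=\tilde\varphi\bigl(\iota^{-1}(K)\cap B_4\bigr),\qquad K\in\K(\Sp^n).
\]
This is a valuation. If $K$ misses $\iota B_3$, then $\mu$ vanishes near $K$ by \eqref{eq:cutprop}. Otherwise $K$ meets the interior of
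$\iota B_4$, and $\mu$ is continuous at $K$ by (F1). So $\mu\in\CV$, and $\mu(\iota A)=\varphi(A)$ for $A\in\K_1$.

Approximate $\mu$ by Theorem~\ref{thm:dense}, and pull the forms back by $\iota$ and $J$. This gives smooth approximations of $\varphi$ on
$\K_1$. By the Weierstrass theorem, the resulting forms can be approximated uniformly over $B_1$ by forms whose coefficients are polynomial in $y$.
These define valuations that are polynomial under translations. They still approximate $\varphi$ on $\K_1$, by the mass bound in (F4).
\end{proof}

\section{Measurable valuations on polytopes}\label{sec:meas}

Put $d=n+1$. We identify spherical polytopes with polyhedral cones in $\R^d$, so that valuations vanish at $\{0\}$. A valuation is
\emph{simple} if it vanishes on cones of dimension less than $d$. Simple valuations are additive over finite subdivisions
\cite[Lemma 3.6]{WW}. Call a valuation \emph{measurable} if its value at $\pos v$ is a Lebesgue measurable function of $v\in GL(d,\R)$.

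A submersion is locally a projection, so Fubini's theorem gives the following fact.
\begin{itemize}
\item[(M)] If $\pi$ is a smooth surjective submersion, then a function $f$ is Lebesgue measurable if and only if $f\circ\pi$ is.
\end{itemize}

\begin{lemma}\label{lem:simple}
Let $d\ge2$. Let $\eta$ be a simple, measurable, $SO(d)$-invariant valuation on the polyhedral cones in $\R^d$, with $\eta(\R^d)=0$.
Then $\eta=0$.
\end{lemma}

\begin{proof}
We use induction on $d$.

\emph{Step 1: $\eta$ vanishes on cones containing a line.} For $d=2$, two opposite half-planes are congruent and their values sum to
$\eta(\R^2)=0$. This proves the claim.

For $d\ge3$, fix a unit vector $w$, and put $\eta'(C)=\eta(\R w+C)$ for cones $C\subset w^\perp$. This is a simple $SO(w^\perp)$-invariant
valuation with $\eta'(w^\perp)=0$. We check that it is measurable. Let $q$ range over the $(d-1)$-tuples for which $(w,q)$ is a basis.
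For either sign, the map $(g,\lambda,q)\mapsto g(\pm\lambda w,q)$, with $g\in SO(d)$ and $\lambda>0$, is a surjective submersion onto $GL(d,\R)$.
By invariance and (M), the functions $q\mapsto\eta(\pos(\pm w,q))$ are measurable. Their sum is $\eta'(\pos\bar q)$, where $\bar q$ is the orthogonal
projection of $q$ to $w^\perp$. By (M) again, $\eta'$ is measurable. The induction hypothesis gives $\eta'=0$.

\emph{Step 2: a flag identity.} Put $F(v)=\sgn(\det v)\,\eta(\pos v)$ for $v\in GL(d,\R)$. This function is alternating in the columns, and invariant
under left multiplication by $SO(d)$. By Step 1, replacing $v_i$ by $-v_i$ changes the sign of $\eta(\pos v)$. So $F$ is unchanged when a column is multiplied
by any nonzero scalar.

Let $S\subset\{1,\dots,d\}$ be nonempty, and let $y=\sum_{i\in S}a_iv_i$ with all $a_i\ne0$. Then
\begin{equation}\label{eq:star}
 F(v)=\sum_{i\in S}F(v_1,\dots,v_{i-1},y,v_{i+1},\dots,v_d).
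\end{equation}
Indeed, after rescaling the columns we may assume that all $a_i=1$. Then \eqref{eq:star} expresses additivity over the stellar subdivision at $y$.

Fix $v$, and let $X=(x_1,\dots,x_d)$ be a matrix with independent standard Gaussian entries. Let $y_S$ be the orthogonal projection of $x_{|S|}$ onto
$\spn(v_i:i\in S)$. Almost surely, every $y_S$ has only nonzero coordinates in the basis $(v_i)_{i\in S}$.

Apply \eqref{eq:star} with $S=\{1,\dots,d\}$ and $y=y_S$. In each resulting term apply it again, with $S$ the set of columns not yet replaced. Continue until
all columns are replaced. Writing $\pi[k]=\{\pi(1),\dots,\pi(k)\}$ for a permutation $\pi$, we obtain
\[
 F(v)=\sum_{\pi}\sgn(\pi)\,F(y_{\pi[1]},\dots,y_{\pi[d]}).
\]
Choose $g_\pi\in SO(d)$ that maps the standard flag to the flag of $(v_{\pi(1)},\dots,v_{\pi(d)})$. Let $T(X)$ be the upper triangular part of $X$, and put
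$Z(X)=F(T(X))$. Then $(y_{\pi[1]},\dots,y_{\pi[d]})=g_\pi T(g_\pi^{-1}X)$, so
\begin{equation}\label{eq:flag}
 F(v)=\sum_\pi\sgn(\pi)\,Z(g_\pi^{-1}X)\qquad\text{almost surely}.
\end{equation}
This is Lotz's identity \cite{L2}, with $d$ independent apices in place of one.

\emph{Step 3: boundedness and vanishing.} For $g\in SO(d)$ and $R$ invertible upper triangular, the map $(g,R)\mapsto gR$ is a surjective submersion onto
$GL(d,\R)$, and $F(gR)=F(R)$. By (M), $Z$ is measurable. It is finite almost everywhere, so there is a number $L$ with $\mathbb P(|Z(X)|>L)<1/d!$.
Neither $Z$ nor $L$ depends on $v$.

Each $g_\pi^{-1}X$ has the same law as $X$. With positive probability, all $d!$ terms of \eqref{eq:flag} are therefore at most $L$ in absolute value. Hence
$|F(v)|\le d!\,L$ for every $v$. In particular $Z$ is bounded, and we may take expectations in \eqref{eq:flag}:
\[
 F(v)=\Bigl(\sum_\pi\sgn\pi\Bigr)\,\mathbb E\,Z(X)=0 .
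\]
So $\eta$ vanishes on simplicial cones. By triangulation, it vanishes on all polyhedral cones.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:meas}]
Extend $\mu$ to all spherical polytopes as in Lemma~\ref{lem:ext}. By uniqueness, the extension is invariant. Let $S_j$ be a great $j$-sphere, and normalize
$V_j(S_k)=\delta_{jk}$. Put
\[
 \eta=\mu-\sum_{j=0}^n\mu(S_j)V_j .
\]
This valuation is measurable and invariant, and it vanishes on all great spheres. We show by induction on $n$ that every such $\eta$ is zero.
By Lemma~\ref{lem:simple}, it suffices to show that $\eta$ is simple.

For $n=1$ we have $2\eta(\{p\})=\eta(S_0)=0$, so $\eta$ is simple. Let $n\ge2$. For $v\in GL(d,\R)$ and $w=v_1+v_2$,
\[
 \eta([w,v_3,\dots,v_d])=\eta([v_1,w,v_3,\dots,v_d])+\eta([w,v_2,\dots,v_d])-\eta([v]).
\]
The right side is measurable in $v$. By (M), $\eta([q])$ is a measurable function of the linearly independent $(d-1)$-tuple $q$. The map
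$(g,q)\mapsto gq$ is a surjective submersion from $SO(d)\times GL(d-1,\R)$ onto the set of these tuples. By invariance and (M), the restriction of $\eta$ to
$\Sp^{n-1}$ is measurable. It vanishes by induction, so $\eta$ is simple by invariance.
\end{proof}

\begin{remark}\label{rem:mono}
Every increasing valuation $\mu$ is measurable. Let $L=\{v\in GL(d,\R):\mu([v])\le c\}$, and let $\Sigma$ be the open set of invertible matrices with positive
entries. Since $[vA]\subset[v]$ for $A\in\Sigma$, we have $L\Sigma\subset L$. As $\Sigma$ is open, $v\Sigma\subset\operatorname{int}L$ for every
$v\in\overline L$. The set $v\Sigma$ has positive lower density at $v$. So $\partial L$ contains no density point of itself, and is therefore a null set.
Hence $L$ is Lebesgue measurable.
\end{remark}

\end{document}
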